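\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Combinatorial Landau--Ginzburg Theory]
{Combinatorial Landau--Ginzburg Theory and its Continuum Limit on Riemannian Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
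\subjclass[2020]{81T08; 81T27; 81T45; 81T60}

\begin{abstract}
We use Whitney forms to define an interacting supersymmetric field theory, the twisted $N=(2,2)$ Landau--Ginzburg model, on any triangulated Riemannian surface. Its correlation functions converge as the mesh goes to zero, at arbitrary coupling, with no counterterms and no normalizing factor. This constructs the model non-perturbatively on every closed oriented Riemannian surface. The combinatorial theory obeys an exact gluing formula, and its cohomology is the topological field theory of the Jacobi ring. Vafa's residue formula follows in every genus, both on each triangulation and in the continuum. The supersymmetries broken by the triangulation are restored in the limit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quantum field theory from triangulations}
Reshetikhin and Vertman \cite{ReVe15} proposed to construct quantum field theories on Riemannian manifolds as limits of theories on simplicial complexes, for which the Atiyah--Segal gluing axiom reduces to Fubini's theorem. They treated the free scalar field. Among the problems they left open are to reach interacting theories in this way and to build topological theories from cochains.

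The divergent, lattice dependent factors in the free partition function on flat surfaces were analysed in \cite{Fin20, IzKh22}. Simplicial approximations of scalar field measures go back to \cite{AlZe90}, and Segal's axioms for $P(\phi)_2$ were proved in the continuum in \cite{Pic08, Lin25}. On the topological side, \cite{CMR20} constructs a perturbative cellular $BF$ theory.

We address both problems with one model, the $N=(2,2)$ Landau--Ginzburg, or Wess--Zumino, model in its $B$-twisted form. On the flat cylinder it was constructed with momentum cutoffs by Jaffe, Lesniewski and Weitsman \cite{JLW87, JLW88, JaLe88}. For a surface of any genus, Vafa \cite{Vaf91} derived a residue formula for its holomorphic correlation functions from the formal path integral. A perturbative treatment was given by Li and Li \cite{LiLi16}.

Lattice versions which keep one supersymmetry have been studied since \cite{SaSa83}, see the survey \cite{CKU09}, and \cite{MMO14} for gauge theory on general discretized surfaces. The evidence that they have a supersymmetric continuum limit is perturbative \cite{GiPo04} or numerical. To our knowledge, the model has not been constructed on curved surfaces, and no lattice regularization of it has been proved to converge.

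\subsection{Gluing and residue formula for the combinatorial model}
Let $W$ be a complex polynomial on $\C^n$ with gradient $\pa W=(W_i)$ and Hessian matrix $W''=(W_{ij})$. We assume throughout that for some $\varepsilon\in(0,1]$
\begin{equation}\label{hyp}
|z|+|W''(z)|^{1+\varepsilon}\le C\,(1+|\pa W(z)|).
\end{equation}
This holds if $\deg W\ge2$ and the top homogeneous part of $W$ has an isolated critical point, hence for all such degrees when $n=1$. It also holds for sums of these polynomials in separate variables. The Jacobi ring $\Jac(W)=\C[z]/(W_1,\dots,W_n)$ has finite dimension $\mu$. It carries the Grothendieck residue $\Res$, which for a Morse function $W$ is $\Res[f]=\sum_{\pa W(z)=0}f(z)/\det W''(z)$.

Let $\Sigma$ be a closed connected oriented Riemannian surface of genus $g$, with a smooth triangulation $K$. Denote by $V^q$ the space of Whitney $q$-forms and by $w_T$ the Whitney $2$-form of a triangle $T$. Put $\Theta=*V^2$, and let $\Pi$ be the orthogonal projection of $L^2(\Sigma)$ onto $\Theta$. The model has an even field $\phi$ and three odd fields $\Psi=(\eta,\theta,\rho)$:
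\[
\phi,\eta\in V^0\otimes\C^n,\qquad \theta\in\Theta\otimes\C^n,\qquad \rho\in V^1\otimes\C^n.
\]
Summing over repeated indices, we define the action
\begin{equation}\label{action}
\begin{split}
S_K={}&\|d\phi\|^2+\|\Pi\,\pa W(\phi)\|^2+\la d\eta^i,\rho^i\ra+\int\theta^i d\rho^i\\
&+\frac12\int W_{ij}(\phi)\,\rho^i\wedge\rho^j+\int\overline{W_{ij}(\phi)}\,\eta^i\theta^j\,\vol .
\end{split}
\end{equation}
In the cochain coordinates $\phi_v,\eta_v,\rho_e$ and $\theta_T=\int\theta\,w_T$ we set
\begin{equation}\label{integral}
\la\mathcal O\ra_K=\int\mathcal O\,e^{-S_K}\prod_v\frac{d^{2n}\phi_v}{\pi^n}\,d^n\eta_v\prod_e d^n\rho_e\prod_T d^n\theta_T .
\end{equation}
We do not divide by the partition function. The overall sign of the Berezin integral is fixed in Lemma \ref{free}, independently of $W$. Our first result is proved in \S\ref{quantum}.

\begin{thm}\label{main1}
\textup{(i)} For every triangulation $K$, all polynomials $f_j\in\C[z]$ and all points $x_j\in\Sigma$,
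\begin{equation}\label{vafa}
\big\la f_1(\phi(x_1))\cdots f_k(\phi(x_k))\big\ra_K=\Res\big[f_1\cdots f_k\,(\det W'')^g\big].
\end{equation}

\textup{(ii)} The model extends to triangulated surfaces with boundary and satisfies the gluing axiom. The state space of a triangulated circle is a complex with cohomology $\Jac(W)$. The partition function of a connected surface of genus $g$ with $b$ boundary circles is a cocycle. Its class, viewed as a multilinear form on $\Jac(W)$, is $\pm\Res[f_1\cdots f_b(\det W'')^g]$.
\end{thm}

\subsection{The discretization limit}
Call $K$ \emph{$\gamma$-regular of mesh $h$} if the barycentric parametrization $F_T$ of each triangle by the standard one satisfies
\[
\gamma^{-1}h|v|\le|dF_T(v)|\le\gamma h|v|,\qquad|\nabla dF_T|\le\gamma h^2.
\]
The standard subdivisions of a fixed smooth triangulation are an example, with $h=2^{-j}$. No periodicity or nesting is required in general. An \emph{observable} is a linear combination of expressions
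\[
\mathcal O=F\big(f_1(\phi),\dots,f_k(\phi)\big)\,\la\Psi,s_1\ra\cdots\la\Psi,s_m\ra .
\]
Here $f_j\in\C[z]$, the $s_j$ are smooth, and $F$ is a continuous function of polynomial growth on $H^{-2}(\Sigma)^k$. It need not be holomorphic. Thus all polynomials in the smeared fields $\phi,\bar\phi,\eta,\theta,\rho$ are observables. Our main result, proved in \S\ref{limit}, is the following.

\begin{thm}\label{main2}
For every observable $\mathcal O$ and every $\gamma$ the limit
\[
\la\mathcal O\ra_\Sigma=\lim_{h\to0}\la\mathcal O\ra_K
\]
along $\gamma$-regular triangulations exists. It depends neither on the triangulations nor on $\gamma$. On observables without odd fields it is given by a finite complex measure. This measure is absolutely continuous with respect to the product of Lebesgue measure on the constants and the Gaussian free field of mean zero.
\end{thm}

The density is made explicit in \S\ref{end}. The action \eqref{action} has a single supersymmetry $Q$. The others involve the Hodge star, which does not preserve Whitney forms. They reappear in the limit.

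\begin{cor}\label{main3}
\textup{(i)} Vafa's formula holds in the continuum. For smooth $2$-forms $\chi_j$ of integral one,
\[
\Big\la\prod_j\int f_j(\phi)\,\chi_j\Big\ra_\Sigma=\Res\big[f_1\cdots f_k\,(\det W'')^g\big].
\]

\textup{(ii)} On every $\Sigma$, the Ward identities of both scalar supersymmetries hold for all polynomials in the smeared fields. On a flat torus those of all four supersymmetries hold.
\end{cor}

Several ideas in the proofs are borrowed. The localization is Vafa's, made rigorous here in finite dimensions. Regularized fermion determinants are due to Seiler \cite{Sei75}. Their combination with a boson--fermion cancellation and with Nelson's argument \cite{Nel66} follows \cite{JaLe88}. Treating cochains as fermions goes back to \cite{BeJo82}.

There are three new ingredients. Whitney forms make \eqref{action} exactly supersymmetric. The divergences then cancel through an exact identity \eqref{cancel}, which holds on any triangulation and needs no asymptotics of discrete Green functions. Finally, we prove stability although the averaged potential $\|\Pi\,\pa W\|^2$ does not by itself control the field.

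In \S\ref{analytic} we collect the analytic tools, and \S\ref{approx} contains the approximation theory. The classical combinatorial model is studied in \S\ref{classical} and its quantization in \S\ref{quantum}. The continuum limit occupies \S\ref{limit}. We end with some open questions.

\tableofcontents

\section{The analytic Dirac--K\"ahler operator and regularized Pfaffians}\label{analytic}

We write $\la\cdot,\cdot\ra$ for the complex \emph{bilinear} $L^2$-product and $X^t$ for the transpose. The symbol $\|\cdot\|$ denotes the Hermitian $L^2$-norm or the operator norm, and $\|\cdot\|_p$ is the norm of the Schatten class $\mathfrak S_p$. Odd variables commute with differential forms, so $\rho^i\wedge\rho^j$ is symmetric in $i,j$.

\subsection{The Dirac--K\"ahler operator}
On $\mathcal H=L^2(\Omega^0\oplus\Omega^0\oplus\Omega^1)\otimes\C^n$ consider the antisymmetric operators
\[
D(\eta,\theta,\rho)=(d^*\rho,\,*d\rho,\,-d\eta+*d\theta),\qquad
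M_m(\eta,\theta,\rho)=(\bar m\theta,\,-\bar m\eta,\,-m*\!\rho),
\]
where $m$ is a function with values in symmetric $n\times n$ matrices. The last four terms of \eqref{action} are the quadratic form $\frac12\la\Psi,(D+M_{W''(\phi)})\Psi\ra$.

Let $P$ be the projection onto $\ker D$ and put $H=PM_1P$. Let $G$ be the Green operator of the Laplacian $\Delta\ge0$ on functions, equal to zero on constants. Put $a=dG$ and $\sigma=-*dG$. Then $\Gamma=(D+H)^{-1}$ maps $L^2$ to $H^1$, and
\begin{equation}\label{gamma}
\Gamma=\Gamma'+Y,\qquad\Gamma'(f,f',\beta)=(-a^t\beta,\,-\sigma^t\beta,\,af+\sigma f').
\end{equation}
Here $Y$ inverts $H$ on $\ker D$. The operator $\Gamma'$ exchanges functions and $1$-forms, while $Y$ and $M_m$ preserve them.

\subsection{Regularized Pfaffians}
The determinant $\det_3(1+A)=\det((1+A)e^{-A+A^2/2})$ is continuous on $\mathfrak S_3$. For $2<p\le3$ it satisfies \cite[XI.9]{DuSc63}
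\begin{equation}\label{det3}
|\det\nolimits_3(1+A)|\le\exp(C_p\|A\|_p^p).
\end{equation}
Suppose that $\lambda\mapsto\det_3(1+\lambda A)$ has an entire square root. Normalize it to be $1$ at $\lambda=0$, and let $\Pf_3(A)$ be its value at $\lambda=1$. By Montel's theorem such operators $A$ form a closed subset of $\mathfrak S_3$, on which $\Pf_3$ is continuous.

If $X,X_0$ are finite antisymmetric matrices and $A$ is similar to $X_0^{-1}(X-X_0)$, then $A$ is of this kind and
\begin{equation}\label{pf}
\Pf X/\Pf X_0=\exp\big(\tfrac12\tr A-\tfrac14\tr A^2\big)\Pf_3(A).
\end{equation}

\subsection{Residues}
By \eqref{hyp} the map $\pa W:\C^n\to\C^n$ is proper. We use two facts from \cite[Ch.~5]{GrHa78}. The form $\Res[ff']$ is nondegenerate on $\Jac(W)$. Moreover, the sum of $f/\det W''$ over the fibre $\pa W=w$ extends to an entire function of $w$, with value $\Res[f]$ at $w=0$. The substitution $w=\pa W(z)$ and the mean value property therefore give, for every $v>0$,
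\begin{equation}\label{res}
\Res[f]=\frac{v^n}{\pi^n}\int_{\C^n}f\;\overline{\det W''}\;e^{-v|\pa W|^2}\,d^{2n}z .
\end{equation}

\section{Approximation theory for Whitney forms}\label{approx}

\subsection{The combinatorial propagator}
Let $D_K$ be the antisymmetric operator on $\mathcal H_K=(V^0\oplus\Theta\oplus V^1)\otimes\C^n\subset\mathcal H$ with
\[
\tfrac12\la\Psi,D_K\Psi\ra=\la d\eta^i,\rho^i\ra+\int\theta^id\rho^i .
\]
Its kernel is spanned by the constants in $V^0$, by $\Pi1\in\Theta$ and by the discrete harmonic $1$-forms. Let $P_K$ be the projection onto this kernel. By Poincar\'e duality $H_K=P_KM_1P_K$ is invertible on it. We extend $\Gamma_K=(D_K+H_K)^{-1}$ by zero to $\mathcal H$.

Then $\Gamma_K=\Gamma_K'+Y_K$ has the form \eqref{gamma}, with the following operators $a_K$ and $\sigma_K$. First, $a_Kf=dG_Kf$ is the orthogonal projection of $af$ onto $dV^0$. Here $G_K=a_K^ta_K$ is the discrete Green operator. Second, $\sigma_Kf\in V^1$ is orthogonal to all closed Whitney forms, and
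\begin{equation}\label{sigma}
*d\,\sigma_K=\Pi-\Pi_0 ,
\end{equation}
where $\Pi_0$ projects onto the line through $\Pi1$. We put $v_K=\|\Pi1\|^2$.

\subsection{Convergence of the propagator}
Let $K$ be $\gamma$-regular of mesh $h\le1/4$, and put $\ell=\log(1/h)$. Constants may depend on $\Sigma$ and $\gamma$, but not on $K$. The first estimate below is standard, cf.\ \cite{Dod76, LeSt16}. We include the short proof available on surfaces.

\begin{lemma}\label{fem}
We have $\|\Gamma_K-\Gamma\|+\|H_K-H\|\le Ch$. The space $\ker D_K$ has a basis within $L^2$-distance $Ch$ of a fixed basis of $\ker D$. Moreover,
\begin{equation}\label{log}
\sup_x\int|\Gamma_K(x,y)|^2\,dy=\sup_y\int|\Gamma_K(x,y)|^2\,dx\le C\ell .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ be the de Rham map followed by the Whitney map. By the trace theorem it is defined on $1$-forms of class $H^1$, and it commutes with $d$. On the standard triangle it reproduces constant forms. Also $*w_T$ is constant on $T$ up to a factor $1+O(h)$. Scaling and the Poincar\'e inequality give
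\[
\|\beta-I\beta\|\le Ch\|\beta\|_{H^1},\qquad\|u-\Pi u\|\le Ch\|u\|_{H^1}
\]
for $1$-forms $\beta$ and functions $u$.

Since $Iaf\in dV^0$, we get $\|a_K-a\|\le Ch$. If $f\in\Theta$ has mean zero, then $*dI\sigma f=f$. Thus $\sigma_Kf$ is the projection of $I\sigma f$ onto the orthogonal complement of the closed Whitney forms. That projection fixes $\sigma f$, so $\|\sigma_Kf-\sigma f\|\le Ch\|f\|$. For general $f$ we use $\sigma_K=\sigma_K(\Pi-\Pi_0)$ and $\|(1-\Pi+\Pi_0)\sigma^t\|\le Ch$. The latter holds because $\sigma^t$ maps $L^2$ to $H^1$-functions of mean zero.

In the same way, projecting $I\beta$ off $dV^0$ gives a discrete harmonic form within $O(h)$ of a given harmonic form $\beta$, in the same cohomology class. Together with $\|\Pi1-1\|\le Ch$, this proves the first two assertions.

On a triangle, Whitney forms obey $\|\cdot\|_{L^\infty(T)}\le Ch^{-1}\|\cdot\|_{L^2(T)}$. The embedding $H^1\subset L^q$ has norm at most $C\sqrt q$. Hence
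\[
\|\Gamma_Ku\|_{L^\infty(T)}\le Ch^{-1}\big(\|(\Gamma_K-\Gamma)u\|+\|\Gamma u\|_{L^2(T)}\big)\le C\big(1+h^{-2/q}\sqrt q\,\big)\|u\| .
\]
Taking $q=2\ell$ and using $\Gamma_K^t=-\Gamma_K$ gives \eqref{log}.
\end{proof}

\subsection{Square roots}
The operator $\Gamma_K$ is real and antisymmetric. Write $\Gamma_K=B_KB_K'$ with $B_K=|\Gamma_K|^{1/2}$ and $B'_K=\Gamma_K|\Gamma_K|^{-1/2}$, and likewise $\Gamma=BB'$. Both factors are $\frac12$-H\"older functions of the self-adjoint operator $i\Gamma_K$. Such functions are $\frac12$-H\"older in the operator norm \cite{AlPe10}, so
\begin{equation}\label{root}
\|B_K-B\|+\|B'_K-B'\|\le Ch^{1/2}.
\end{equation}
We also have
\begin{equation}\label{HS}
|\tr B'_KM_mB_K|+\|B'_KM_mB_K\|_2\le C\ell^{1/2}\|m\|_{L^2}.
\end{equation}
Indeed, $\|M_m\Gamma_K\|_2$ and $\|M_m^*\Gamma_K\|_2$ obey this bound by \eqref{log}. Their product dominates $\|B'_KM_mB_K\|_2^2=\tr(M_m^*|\Gamma_K|M_m|\Gamma_K|)$. The trace equals $\tr(M_mY_K)=\tr(M_m\Gamma_KP_K)$, and $P_K$ has fixed rank.

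\section{Classical field theory on a triangulated surface}\label{classical}

In this section and the next, $K$ is any compact oriented triangulated surface, possibly with boundary $L$. The metric need only be smooth on each triangle.

\subsection{Supersymmetry}
Define an odd derivation $Q$ by
\begin{equation}\label{Q}
Q\phi=0,\quad Q\bar\phi=\eta,\quad Q\eta=0,\quad Q\rho=d\phi,\quad Q\theta^i=\Pi\,W_i(\phi).
\end{equation}
It is well defined since $dV^0\subset V^1$, and $Q^2=0$.

\begin{lemma}\label{susy}
$QS_K=\int_LW_i(\phi)\rho^i$.
\end{lemma}

\begin{proof}
The action can be written as
\[
S_K=Q\Big(\la\rho^i,d\bar\phi^i\ra+\la\theta^i,\overline{W_i(\phi)}\ra\Big)+\int\Big(\theta^id\rho^i+\frac12W_{ij}(\phi)\rho^i\wedge\rho^j\Big).
\]
As $*d\rho^i\in\Theta$, the projection $\Pi$ may be dropped when $Q$ is applied to the last integral. The result is $\int\big(W_i\,d\rho^i+W_{ij}\,d\phi^j\wedge\rho^i\big)=\int d(W_i(\phi)\rho^i)$. Stokes' theorem applies, because $\phi$ is continuous and the tangential components of $\rho$ match along edges.
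\end{proof}

\subsection{Coercivity}
Put $u(z)=1+|\pa W(z)|$ and $r=(1+1/\varepsilon)\deg W$. For an edge or triangle $T$, let $o_T$ be the diameter of $\phi(T)\subset\C^n$. Let $y_T$ be the average of $\pa W(\phi)$ over $T$ in barycentric coordinates. Summing over triangles, we have
\[
\|\Pi\,\pa W(\phi)\|^2=\sum_T|y_T|^2/\|w_T\|^2 .
\]

\begin{lemma}\label{coer}
For $x\in T$ we have $|\phi(x)|\le Cu(\phi(x))\le C'\big(|y_T|+(1+o_T)^r\big)$, with constants depending only on $W$.
\end{lemma}

\begin{proof}
By \eqref{hyp}, $\log u$ is Lipschitz. Cauchy's estimates on unit balls then bound all derivatives of $W$ of order at least two by $Cu^{1/(1+\varepsilon)}$. Taylor expansion of $\pa W$ at $z=\phi(x)$ gives
\[
u(z)\le1+|y_T|+Cu(z)^{1/(1+\varepsilon)}(1+o_T)^{\deg W}.
\]
Now apply Young's inequality.
\end{proof}

For fixed $K$, the sum of the first two terms of \eqref{action} therefore grows at least like a positive power of $|\phi|$. Hence $e^{-S_K}$ is a Schwartz function of $\phi$, and \eqref{integral} converges.

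\section{Discrete quantum Landau--Ginzburg theory}\label{quantum}

\subsection{Closed surfaces}
Let $K$ be closed and connected. Decompose the fields orthogonally as
\[
\phi=z+\phi',\quad\eta=\eta_0+\eta',\quad\theta=\theta_0\,\Pi1+\theta',\quad\rho=\rho_0+d\chi+\rho'.
\]
Here $z,\eta_0,\theta_0$ are constant and $\phi',\eta',\theta',\chi$ have mean zero. The form $\rho_0$ is discrete harmonic, and $\rho'$ is orthogonal to the closed Whitney forms. We write $\int'$ for the integral \eqref{integral} with the factor $\pi^{-n}d^{2n}z$ omitted.

\begin{lemma}\label{free}
For one choice of sign of the Berezin integral, and all constant symmetric matrices $m$,
\[
\int'\exp\Big(-\|d\phi'\|^2-\tfrac12\la\Psi,(D_K+P_KM_mP_K)\Psi\ra\Big)=v_K^n\,\overline{\det m}\,(\det m)^g .
\]
\end{lemma}

\begin{proof}
Each summand of the decomposition inherits a lattice from the integral chains and cochains. It is $C^0/\Z$ for $\phi',\eta',\chi$, it is $H^1(\Sigma,\Z)$ for $\rho_0$, it is $dC^1$ for $\rho'$, and it is $C_2/\Z[\Sigma]$ for $\theta'$. The integral cohomology has no torsion, so up to sign the measure is the product of the lattice measures.

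Up to sign, the integral over $\eta',\chi$ is the $n$-th power of the determinant of the Dirichlet form on $C^0/\Z$. The integral over $\phi'$ is its inverse. The pairing $\int\theta'd\rho'$ is unimodular and contributes $\pm1$. The term $v_K\bar m_{ij}\eta_0^i\theta_0^j$ contributes $\pm v_K^n\overline{\det m}$. A symplectic basis of $H^1(\Sigma,\Z)$ shows that $\frac12m_{ij}\int\rho_0^i\wedge\rho_0^j$ contributes $\pm(\det m)^g$. None of the signs depends on $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} \textup{(i)}]
In each term of $Q$ the coefficient does not depend on the variable being differentiated. So $\int QF=0$ for Schwartz functions $F$. The observable in \eqref{vafa} is annihilated by $Q$. By Lemma \ref{susy}, its integral does not change when we add $(t-1)Q\la\rho^i,d\bar\phi^i\ra$ to $S_K$, for $t\ge1$. This multiplies $\|d\phi'\|^2+\la d\eta',d\chi\ra$ by $t$.

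Rescale $\phi',\eta',\chi$ by $t^{-1/2}$. The even and odd Jacobians cancel. After the odd integration, the integrand is a polynomial in $t^{-1/2}$ and the even variables, multiplied by
\[
\exp\big(-\|d\phi'\|^2-\|\Pi\,\pa W(z+t^{-1/2}\phi')\|^2\big).
\]
By Lemma \ref{coer} this decays rapidly in $(z,\phi')$, uniformly in $t\ge1$. We may thus let $t\to\infty$ under the integral.

The limiting action is $v_K|\pa W(z)|^2$, plus the action of Lemma \ref{free} with $m=W''(z)$, plus terms which contain $\rho'$ but not $\theta'$. These terms do not contribute, since the integral over $\theta'$ already supplies all components of $\rho'$. Lemma \ref{free} and \eqref{res} now give \eqref{vafa}.
\end{proof}

\subsection{State spaces and gluing}
To a closed oriented triangulated $1$-manifold $L$ we assign the space $\mathcal F(L)$ of Schwartz functions of the $\phi_v$, with values in the Grassmann algebra of the $\eta_v$ and $\rho_e$. Here $v,e$ run over the vertices and edges of $L$. Put
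\[
Q_L=Q+\int_LW_i(\phi)\rho^i .
\]
Then $Q_L^2=\int_Ld(W(\phi))=0$. If $\bar L$ has the opposite orientation, integration of products is a pairing of complexes $\mathcal F(\bar L)\otimes\mathcal F(L)\to\C$.

For $K$ with boundary $L$, define $Z_K\in\mathcal F(L)$ by integrating $e^{-S_K}$ over the variables which do not belong to $L$. We allow insertions $f(\phi(x))$ with $f\in\C[z]$. Lemma \ref{susy} shows that $Q_LZ_K=0$.

Let $L=L_1\sqcup L_2\sqcup L_3$, and let the triangulated surface $K_\iota$ arise from $K$ by an orientation reversing simplicial isomorphism $\iota:L_1\to L_2$. The action is a sum over triangles, and each term depends only on the variables of its closed triangle. With compatible orderings of the odd variables, Fubini's theorem gives the gluing formula
\begin{equation}\label{glue}
Z_{K_\iota}(\Phi_3)=\int Z_K(\iota^*\Phi_2,\Phi_2,\Phi_3)\,d\Phi_2 ,
\end{equation}
where $\Phi_j$ stands for the variables of $L_j$.

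\begin{prop}\label{states}
If $L$ consists of $b$ circles, the cohomology of $(\mathcal F(L),Q_L)$ has dimension $\mu^b$.
\end{prop}

\begin{proof}
Identify $\eta_v$ with $d\bar\phi_v$ and put $x_e=\int_ed\phi$. Then $Q_L=\bar\pa+\delta$, where
\[
\delta=\sum_e\Big(x_e\cdot\frac\pa{\pa\rho_e}+y_e\cdot\rho_e\Big).
\]
This is the tensor product of the matrix factorizations which Khovanov and Rozansky \cite{KhRo08} assign to arcs.

For the pointwise adjoint $\delta^\dagger$, the graded commutator $[Q_L,\delta^\dagger]$ is $\sum_e(|x_e|^2+|y_e|^2)$ plus a nilpotent matrix with polynomial entries. By Lemma \ref{coer} it is invertible outside a compact set. There $\mathsf h=\delta^\dagger[Q_L,\delta^\dagger]^{-1}$ is a contracting homotopy, and all its derivatives grow at most polynomially. Let $\zeta$ be a cutoff function equal to $1$ near that compact set. The map $1-[Q_L,(1-\zeta)\mathsf h]$ takes values in compactly supported functions. Hence Schwartz functions and smooth functions give the same cohomology. The Dolbeault lemma reduces the smooth complex to entire functions of $\phi$, tensored with the Grassmann algebra of $\rho$, with differential $\delta$.

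We now exclude variables as in \cite{KhRo08}. Mark one edge on each circle. The $x_e$ of the unmarked edges form part of a linear coordinate system. Setting them and the corresponding $\rho_e$ to zero is a surjective map of complexes. Its kernel is acyclic for the Koszul differential $\sum x_e\cdot\pa/\pa\rho_e$ of the unmarked edges. That differential lowers the degree in the unmarked $\rho_e$ and the rest of $\delta$ does not, so the kernel is acyclic for $\delta$.

The image is the Koszul complex of the functions $W_i(z_c)$, with one variable $z_c\in\C^n$ for each circle. These $nb$ functions have finitely many common zeros. The cohomology is therefore $\Jac(W)^{\otimes b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1} \textup{(ii)}]
Fill each boundary circle with a triangulated disc, and insert a polynomial $f$ running through a basis of $\Jac(W)$. Two such discs glue to a sphere. By \eqref{glue} and \eqref{vafa}, their pairings form the invertible matrix $\pm\Res[ff']$. By Proposition \ref{states}, products of disc states are bases of the cohomology of $\mathcal F(L)$ and of $\mathcal F(\bar L)$, and the pairing between these is perfect. The class of $Z_K$ is thus determined by its pairings with discs, which are computed by \eqref{vafa}.
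\end{proof}

\section{From the discrete theory to the continuum}\label{limit}

We return to a closed surface $\Sigma$ and $\gamma$-regular triangulations. Fix a sequence $K_j$ of standard subdivisions, of mesh $2^{-j}$, and enlarge $\gamma$ so that they are $\gamma$-regular. The positive constants $C,c,\kappa,\alpha$ may change from line to line, but never depend on $K$.

\subsection{A common probability space}
Let $z\in\C^n$ be random with density $c_0^{-1}\pi^{-n}\exp(-|z|^{1/r})$. Let $\xi^1,\dots,\xi^n$ be complex white noises on the real Hilbert space $\mathfrak h=L^2\Omega^1$, independent of each other and of $z$. Put
\[
e_K(x)=a_K(\cdot,x)\in\mathfrak h,\qquad\psi_K^i(x)=\xi^i(e_K(x)),\qquad\phi_K=z+\psi_K .
\]
The field $\psi_K$ has covariance $G_K(x,y)=\la e_K(x),e_K(y)\ra$, so its density is proportional to $e^{-\|d\psi_K\|^2}$. By \eqref{log} we have $|G_K|\le C\ell$. The form $d\psi_K$ is the orthogonal projection of $\xi$ onto $dV^0$.

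To generate the odd insertions, fix an antisymmetric operator $N$ of finite rank with smooth kernel. Put $M_K=M_{W''(\phi_K)}$ and
\[
A_K=B_K'(M_K+N-H_K)B_K .
\]
Integrating out the odd fields with the help of Lemma \ref{free} and \eqref{pf}, we obtain
\begin{equation}\label{density}
\begin{split}
&\big\la F\,e^{-\frac12\la\Psi,N\Psi\ra}\big\ra_K=\E\big[F(\phi_K)\,\varrho_K\big],\qquad\varrho_K=c_0\,v_K^n\,e^{-X_K}\Pf_3(A_K),\\
&X_K=\|\Pi\,\pa W(\phi_K)\|^2-\tfrac12\tr A_K+\tfrac14\tr A_K^2-|z|^{1/r}.
\end{split}
\end{equation}

We call a family of random variables \emph{moderate} if its $L^q$-norms are at most $C(q\ell)^\kappa$ for all $q\ge2$. We call it \emph{negligible} if they are at most $Cq^\kappa h^\alpha$. The same words apply to deterministic quantities. Positive powers of negligible families are negligible, and so are their products with moderate ones.

A family $\Xi_K$ with values in a Banach space \emph{converges with a rate} if $\Xi_K-\Xi_{K'}$ is negligible for all pairs $K,K'$ whose meshes satisfy $h/2\le h'\le2h$. Below, $K,K'$ always denotes such a pair. Telescoping along the sequence $K_j$, we then find a limit $\Xi$ such that $\Xi_K-\Xi$ is negligible.

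\subsection{Holomorphic functions of the field}
For $j\ge0$ define $U_K^j:\mathfrak h^{\otimes j}\to L^2(\Sigma)$ by $(U^j_Kv)(x)=\la v,e_K(x)^{\otimes j}\ra$. The operator $U^j_K(U^j_K)^t$ has the kernel $G_K(x,y)^j$.

\begin{lemma}\label{U}
The Hilbert--Schmidt norm of $U^j_K$ and its operator norm as a map to $H^1$ are moderate. The norms $\|U^j_K-U^j_{K'}\|$ and $\|G_K^j-G_{K'}^j\|_{L^2(\Sigma\times\Sigma)}$ are negligible.
\end{lemma}

\begin{proof}
We have $\|U_K^j\|_2^2=\int G_K(x,x)^j$. Suppose that $X:\mathfrak h\to L^2$ has kernel $t(x)\in\mathfrak h$, and let $b(x)$ be a bounded function with values in a Hilbert space. Then $v\mapsto\la v,t(x)\otimes b(x)\ra$ has norm at most $\|X\|\sup|b|$, because it is $X\otimes1$ followed by the pointwise pairing with $b$.

Apply this to the Leibniz expansion of $d(e_K^{\otimes j})$, with the projection $X=d\,a_K^t$. This gives the $H^1$-bound. Apply it to the telescopic expansion of $e_K^{\otimes j}-e_{K'}^{\otimes j}$, with $X=a_K^t-a_{K'}^t=O(h)$. This bounds $\|U^j_K-U^j_{K'}\|$. The last claim follows from this bound and the Hilbert--Schmidt bound.
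\end{proof}

\begin{lemma}\label{holo}
For $f\in\C[z]$, the norm $\|f(\phi_K)\|_{L^\infty}$ is moderate, and $f(\phi_K)$ converges with a rate in $H^{-2}$.
\end{lemma}

\begin{proof}
The supremum of $|\psi_K|$ is attained at one of $O(h^{-2})$ vertices, where $\psi_K$ is Gaussian with variance $O(\ell)$. Also $|z|$ is moderate. This gives the first claim. For a multi-index $\beta$ with $|\beta|=j$, Wick's theorem gives
\[
\E\|\psi_K^\beta-\psi_{K'}^\beta\|^2_{H^{-2}}=\beta!\,\|(1+\Delta)^{-1}(U^j_K-U^j_{K'})\|_2^2 .
\]
This is negligible, since $(1+\Delta)^{-1}\in\mathfrak S_2$. Higher moments follow from hypercontractivity: the $L^q$-norm of a Gaussian polynomial of degree $j$ is at most $(q-1)^{j/2}$ times its $L^2$-norm, see \cite[Ch.~5]{Jan97}.
\end{proof}

We denote the limit by $f(\phi)$.

\subsection{Cancellation of the divergences}
Both terms of
\[
R_K=\|\Pi\,\pa W(\phi_K)\|^2+\tfrac14\tr(\Gamma'_KM_K)^2
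\]
diverge as $h\to0$.

\begin{prop}\label{R}
$R_K$ converges with a rate.
\end{prop}

\begin{proof}
Multiplying out the blocks in \eqref{gamma}, we find
\[
\tfrac14\tr(\Gamma'_KM_K)^2=\int_y\int_xW_{ij}(\phi_K(x))\,\overline{W_{ij}(\phi_K(y))}\;d_xG_K(x,y)\wedge\sigma_K(x,y)\;dy .
\]
Using Wick ordering with respect to $\psi_K$, put
\[
\mathsf w_k(x,y)={:}\,W_{i_1\dots i_k}(\phi_K(x))\,\overline{W_{i_1\dots i_k}(\phi_K(y))}\,{:}\,.
\]
This vanishes for $k>\deg W$. Contractions occur only between a holomorphic and an antiholomorphic factor. Hence, with the arguments as above,
\[
W_i\overline{W_i}=\sum_{k\ge0}\frac{G_K^k}{k!}\,\mathsf w_{k+1},\qquad W_{ij}\overline{W_{ij}}=\sum_{k\ge1}\frac{G_K^{k-1}}{(k-1)!}\,\mathsf w_{k+1}.
\]
It follows that $R_K=\sum_{k\ge0}\frac1{k!}\iint t^k_K\,\mathsf w_{k+1}$, where by \eqref{sigma}
\begin{equation}\label{cancel}
t_K^k=G_K^k\,\Pi+*_x\big(d_xG_K^k\wedge\sigma_K\big)=*_xd_x\big(G_K^k\,\sigma_K\big)+G_K^k\,\Pi_0 .
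\end{equation}
All products in \eqref{cancel} are pointwise products of kernels. Fix $k$, and let $\mathcal T_K$ be the operator with kernel $t^k_K$.

By \eqref{log} and the Cauchy--Schwarz inequality, the integral of $|a_K(x,y)||\sigma_K(x,y)|$ over either variable is $O(\ell)$. That of $|\Pi(x,y)|$ is bounded. The first expression in \eqref{cancel} and Schur's test show that $\|\mathcal T_K\|$ is moderate.

The second expression gives, for smooth functions $f,f'$,
\begin{equation}\label{weak}
\la f,\mathcal T_Kf'\ra=-\iint G_K^k\,df(x)\wedge\sigma_K(x,y)\,f'(y)+\iint G_K^k\,\Pi_0(x,y)f(x)f'(y).
\end{equation}
Pointwise multiplication of a kernel by $G_K^k=\la e_K(x)^{\otimes k},e_K(y)^{\otimes k}\ra$ increases its operator norm by at most the factor $\sup|e_K|^{2k}$. So by Lemma \ref{fem} we may replace $\sigma_K$ and $\Pi_0$ in \eqref{weak} by those of $K'$, at negligible cost. Their kernels have moderate $L^2$-norms, so by Lemma \ref{U} we may then replace $G_K^k$ by $G_{K'}^k$. Thus $\mathcal T_K-\mathcal T_{K'}$ is negligible as a form on $C^1\times C^0$, and hence on $H^3\times H^3$. By interpolation with the $L^2$-bound it is negligible on $H^1\times H^1$.

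Now consider $\mathcal X_K=(U_K^j)^t\,\mathcal T_K\,U_K^{j'}$. By Lemma \ref{U} and the two bounds just proved, $\|\mathcal X_K\|_1$ is moderate and $\|\mathcal X_K-\mathcal X_{K'}\|$ is negligible. Since $\|\cdot\|_2^2\le\|\cdot\|_1\|\cdot\|$, the norm $\|\mathcal X_K-\mathcal X_{K'}\|_2$ is negligible too. For $|\beta|=j$ and $|\beta'|=j'$, Wick's theorem identifies $\sqrt{\beta!\beta'!}\,\|\mathcal X_K-\mathcal X_{K'}\|_2$ with the $L^2$-distance between
\[
\iint t_K^k(x,y)\;{:}\,\psi_K(x)^\beta\,\overline{\psi_K(y)}{}^{\,\beta'}{:}
\]
and the same variable for $K'$. Finally, $R_K$ is a finite sum of such variables, with coefficients polynomial in $z,\bar z$. Hypercontractivity completes the proof.
\end{proof}

We can identify the limit of $\mathcal T_K$. By Lemma \ref{U} and interpolation with the bound $|G_K|\le C\ell$, we have $G_K^k\to G^k$ in every $L^q(\Sigma\times\Sigma)$, $q<\infty$. In \eqref{weak} we may first replace $\sigma_K$ by $\sigma=-*dG$, whose kernel lies in $L^{3/2}$. The limit is therefore the distribution
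\begin{equation}\label{tk}
t^k=\frac{\Delta_xG(x,y)^{k+1}}{k+1}+\frac{G(x,y)^k}{\vol(\Sigma)} .
\end{equation}

\subsection{Convergence of the Pfaffian}

\begin{prop}\label{A}
$A_K$ converges with a rate in $\mathfrak S_p$ for each $p>2$, and $X_K$ converges with a rate.
\end{prop}

\begin{proof}
By Lemmas \ref{fem} and \ref{holo} and by \eqref{root}, the operator $A_K-B'(M_K+N-H)B$ has negligible norm. The difference $M_K-M_{K'}$ is moderate on $L^2$. It is negligible as a map $H^2\to H^{-2}$, since $H^2$ is an algebra. By interpolation it is negligible as a map $H^{1/2}\to H^{-1/2}$. Since $|\Gamma|$ is the inverse square root of the Hodge Laplacian off its kernel, $B:L^2\to H^{1/2}$ and $B':H^{-1/2}\to L^2$ are bounded. Hence $\|A_K-A_{K'}\|$ is negligible. By \eqref{HS}, $\|A_K\|_2$ is moderate. The first claim follows from $\|\cdot\|_p\le\|\cdot\|_2^{2/p}\|\cdot\|^{1-2/p}$.

The block structure gives $\tr\Gamma_K'M_K=\tr\Gamma_K'M_KY_KM_K=0$. In the expansion of $X_K-R_K+|z|^{1/r}$, the remaining traces which contain $M_K$ are
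\begin{equation}\label{finite}
\tr Y_KM_K,\qquad\tr(Y_KM_K)^2,\qquad\tr\Gamma_KN\Gamma_KM_K .
\end{equation}
Up to errors $O(h)$ in their coefficients, these are fixed polynomials in numbers $\la s_K,M_Ks_K'\ra$. By Lemma \ref{fem}, the sections $s_K,s'_K$ lie within $O(h)$ of fixed smooth sections. Such numbers converge with a rate by Lemma \ref{holo}. The traces without $M_K$ converge with a rate by Lemma \ref{fem}.
\end{proof}

\subsection{Stability}

\begin{prop}\label{stab}
For each $q<\infty$, the moments $\E|\varrho_K|^q$ are bounded as $h\to0$.
\end{prop}

\begin{proof}
Put $\pp=\|\Pi\,\pa W(\phi_K)\|$ and $u=u(\phi_K)$. We measure the large oscillations of $\phi_K$ on triangles by
\[
\omega=\Big(\sum_T(o_T-\ell)_+^2\Big)^{1/2}.
\]

\emph{Step 1: oscillations.} We have $o_T\le C\|d\psi_K\|_{L^2(T)}$. Hence $\omega$ is a $C$-Lipschitz function of the standard Gaussian vector $d\psi_K$. For the same reason the increments of $\psi_K$ along edges have bounded variance, so $\E\omega^2\le Ch^{-2}e^{-c\ell^2}\le C$. Gaussian concentration for Lipschitz functions yields
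\begin{equation}\label{omega}
\E\,e^{c\omega^2}\le C .
\end{equation}
Call $T$ \emph{bad} if $o_T>2\ell$, and let $\Sigma_0$ be the union of the other triangles. There are at most $\omega^2/\ell^2$ bad triangles. Since $\pp^2$ is comparable to $h^2\sum|y_T|^2$, Lemma \ref{coer} gives
\begin{equation}\label{ubound}
\|u\|_{L^2(\Sigma_0)}\le C(\pp+\ell^r),\qquad|z|\le C\|u\|\le C'(\pp+\ell^r+h\omega^r).
\end{equation}
By \eqref{hyp} and H\"older's inequality, $\|W''(\phi_K)\|_{L^2}\le C\|u\|_{L^2}^{1/(1+\varepsilon)}$, both on $\Sigma$ and on $\Sigma_0$.

\emph{Step 2: a crude bound.} Write $A_K=A_0+A_1$, where $A_1=B_K'M_K\mathbf 1_{\Sigma\setminus\Sigma_0}B_K$. The rank $\nu$ of $A_1$ is at most $7n$ times the number of bad triangles. Thus $\nu\le C\min(\omega^2/\ell^2,h^{-2})$, and $\nu\log(2+\nu)\le C\omega^2/\ell$.

On $\mathcal H_K$ the singular values satisfy $s_{i+\nu}(1+A_K)\le s_i(1+A_0)$. We bound the largest $\nu$ of them by the norm, and use $s\le e^{(s^2-1)/2}$ for the others. This gives
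\[
|\det(1+A_K)|\le\big(1+\|A_0\|+\|A_1\|\big)^\nu\exp\Big(\frac\nu2+|\tr A_0|+\frac12\|A_0\|_2^2\Big).
\]
By \eqref{HS} and \eqref{ubound},
\[
|\tr A_0|+\|A_0\|_2^2\le C\ell(\pp+\ell^r)^{2/(1+\varepsilon)},\qquad1+\|A_0\|+\|A_1\|\le C(\pp+\ell+\omega)^{r+1}.
\]
Now $|\varrho_K|=c_0v_K^n\exp(|z|^{1/r}-\pp^2)\,|\det(1+A_K)|^{1/2}$. Using $\nu\log t\le t+\nu\log\nu$, we obtain
\begin{align*}
\log|\varrho_K|&\le-\pp^2+C\ell(\pp+\ell^r)^{2/(1+\varepsilon)}+C(\pp+\ell+\omega)+C\omega^2/\ell\\
&\le C\ell^\kappa+C\omega+C\omega^2/\ell .
\end{align*}
By \eqref{omega}, for each $q$ and all sufficiently small $h$,
\begin{equation}\label{crude}
\E|\varrho_K|^{2q}\le\exp(C_q\ell^\kappa).
\end{equation}

\emph{Step 3: Nelson's argument.} Take $p=2+\varepsilon$ and put $E_K=-\operatorname{Re}X_K+C_p\|A_K\|_p^p$. Then $|\varrho_K|\le Ce^{E_K}$ by \eqref{det3}, and $E_K$ converges with a rate by Proposition \ref{A}. On the event $\omega\le h^{-1/r}$, the bounds \eqref{HS}, \eqref{ubound} and $\|\cdot\|_p\le\|\cdot\|_2$ give
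\[
E_K\le-\pp^2+C\ell^2(\pp+\ell^r)^{(2+\varepsilon)/(1+\varepsilon)}\le C\ell^\kappa .
\]
By \eqref{omega}, this event fails with probability at most $C\exp(-ch^{-2/r})$.

We apply this to the coarser triangulations $K_j$ with $2\le j\le J=\lfloor\log_2(1/h)\rfloor$. For all $s\ge2$, the $L^s$-norm of $E_K-E_{K_j}$ is at most $Cs^\kappa2^{-\alpha j}$. Markov's inequality with $s=\max(2,2^{\alpha j/(2\kappa)})$ shows that $|E_K-E_{K_j}|>1$ has probability at most $C\exp(-2^{cj})$. Hence, for some $C_1$,
\[
\mathbb P(E_K>C_1j^\kappa)\le C\exp(-2^{cj}),\qquad2\le j\le J .
\]
Split the expectation at these thresholds. Above the last one, use \eqref{crude} and the Cauchy--Schwarz inequality. We get
\[
\E|\varrho_K|^q\le C_q+C_q\sum_{j\ge2}\exp\big(qC_1(j+1)^\kappa-2^{cj}\big)+C\exp\big(C_q\ell^\kappa-2^{cJ-1}\big).
\]
The right side is bounded as $h\to0$.
\end{proof}

\subsection{The continuum theory}\label{end}

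\begin{proof}[Proof of Theorem \ref{main2}]
By Proposition \ref{A} and the continuity of $\Pf_3$, the densities $\varrho_K$ converge in probability to
\begin{equation}\label{rho}
\varrho=c_0\,\vol(\Sigma)^n\,e^{-X}\,\Pf_3\big(B'(M+N-H)B\big),\qquad M=M_{W''(\phi)} .
\end{equation}
Here $X=\lim X_K$ consists of $-|z|^{1/r}$, of the continuum versions of the finite rank traces in the proof of Proposition \ref{A}, and of $R=\lim R_K$. The latter is the Wick polynomial with the kernels \eqref{tk}.

By Proposition \ref{stab}, the convergence holds in every $L^q$, $q<\infty$. By Lemma \ref{holo} the same is true of $F(f_1(\phi_K),\dots,f_k(\phi_K))$. So the expectation in \eqref{density} converges. Its limit can be computed along the fixed sequence $K_j$, and is therefore independent of the triangulations and of $\gamma$. Taking $N=0$ gives the asserted measure.

Products of an odd number of odd fields have integral zero. For even products, choose $N$ such that
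\[
e^{-\frac12\la\Psi,N\Psi\ra}=\prod_j\big(1+\lambda_j\la\Psi,s_{2j-1}\ra\la\Psi,s_{2j}\ra\big).
\]
Then \eqref{density} is a polynomial in $\lambda$ of bounded degree. It converges for each $\lambda$, so its coefficients converge.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
For (i), integrate \eqref{vafa} against the forms $\chi_j$ and let $h\to0$.

For (ii), let $\mathcal O$ be a polynomial in the smeared fields. Then $\la Q\mathcal O\ra_K=0$. In $Q\la\theta^i,s\ra=\la W_i(\phi),\Pi s\ra$ we may replace $\Pi s$ by $s$, with an error that vanishes in the limit by Lemma \ref{holo} and Proposition \ref{stab}. Hence $\la Q\mathcal O\ra_\Sigma=0$, where $Q$ is given by \eqref{Q} without $\Pi$.

The orthogonal operator $\mathcal J(\eta,\theta,\rho)=(\theta,-\eta,*\rho)$ commutes with the continuum operators $D$, $H$ and $M$. Since $R$ does not involve $N$, the density \eqref{rho} is unchanged when $N$ is conjugated by $\mathcal J$. So $\la\cdot\ra_\Sigma$ is $\mathcal J$-invariant. It therefore also satisfies the Ward identity of the second scalar supersymmetry
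\[
Q'\phi=0,\quad Q'\bar\phi=\theta,\quad Q'\theta=0,\quad Q'\rho=-*d\phi,\quad Q'\eta=-\pa W(\phi).
\]

On a flat torus, write $\rho=\rho_1dx^1+\rho_2dx^2$ in a parallel oriented orthonormal frame. The involution exchanging $(\eta,\theta)$ with $(\rho_1,\rho_2)$ commutes with $D$ and $H$, and takes $M$ to $\overline M$. The kernels \eqref{tk} are now real and symmetric. Thus $\mathcal T_K-\mathcal T_K^t$ is negligible on $H^1\times H^1$. Since $\overline{\mathsf w_k(x,y)}=\mathsf w_k(y,x)$, the proof of Proposition \ref{R} shows that $R$ is real. By \eqref{rho}, the involution combined with complex conjugation is a symmetry of $\la\cdot\ra_\Sigma$. It carries $Q$ and $Q'$ to the two remaining supersymmetries, which annihilate $\bar\phi$ and send $\phi$ to $\rho_1$ and $\rho_2$ respectively.
\end{proof}

\section{Conclusion}

For the free scalar field, a continuum limit of the partition function requires the removal of lattice dependent factors. In the present model these factors cancel exactly, by Lemma \ref{free}. The divergences of the interaction cancel by \eqref{cancel}. The only input from approximation theory is the operator norm estimate of Lemma \ref{fem}, which explains why irregular triangulations cause no difficulty.

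We have proved the gluing axiom on every triangulation, and the continuum limit on closed surfaces. In the continuum, gluing is established only for the holomorphic observables, through Corollary \ref{main3}. We have not constructed the limits of the vectors $Z_K\in\mathcal F(L)$ in a Hilbert space. Doing so would give a Segal theory which refines the topological theory of Theorem \ref{main1}, as \cite{Pic08} gives one for $P(\phi)_2$.

The boundary term in Lemma \ref{susy} suggests coupling the model to matrix factorizations of $W$. One may also let the fields take values in a flat Hermitian bundle whose holonomy preserves $W$, which should lead to Landau--Ginzburg orbifolds. Finally, our estimates are not uniform in the area of $\Sigma$. They say nothing about the infrared limit, where the model with $W=z^k$ is expected to approach an $N=2$ minimal model.

\end{document}
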